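# Knotted surfaces and ribbon disks up to unknotted handles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify connected, oriented surfaces in a smooth, oriented 4–manifold up to smooth isotopy and connected sum with unknotted tori. The peripheral system and one homotopy class form a complete invariant. It follows that topologically isotopic surfaces become smoothly isotopic after unknotted handles are added, whatever the fundamental group of the complement. We also show that a slice disk is homotopy-ribbon if and only if it is stably ribbon. For generalized square knots, the fibered disks of Meier and Zupan are stably ribbon, and every ribbon disk is stably isotopic rel-boundary to exactly one of them. Whether these last two statements hold without stabilization remains open.

## 1. Introduction

This paper concerns the classification of the disks bounded by a knot, and more generally of surfaces in a 4–manifold. Meier and Zupan listed all fibered, homotopy-ribbon disks for a generalized square knot $Q_{p,q}=T_{p,q}\#\overline T_{p,q}$ [MZ22, MZ25]. Two problems separate their list from a classification of ribbon disks. The disks on the list are not all known to be ribbon, and a ribbon disk for a fibered knot is not known to be fibered [Mil21, Question 1.4].

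For 4–manifolds, many difficulties of this kind disappear after connected sum with copies of $S^2\times S^2$ [Wal64, Gom84, Kre99]. The corresponding operation on a connected surface is connected sum with the unknotted torus $T\subset S^4$. Two connected surfaces $\Sigma_0$ and $\Sigma_1$ are *stably isotopic* if $\Sigma_0\#^{k_0}T$ and $\Sigma_1\#^{k_1}T$ are smoothly isotopic for some $k_0,k_1\ge0$.

**Question 1.1.** *When are two surfaces stably isotopic? Does a topological isotopy suffice?*

Baykur and Sunukjian proved that homologous surfaces become isotopic once *arbitrary* handles are added [BS16]. Such handles can change the fundamental group of the complement, and they make all slice disks for a knot equivalent. The same authors showed that unknotted handles suffice in favorable cases, notably when the complements have cyclic fundamental group; see also [HK79]. We remove every hypothesis on the group.

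Throughout, $X$ is a compact, connected, oriented, smooth 4–manifold. Surfaces are compact, oriented, smooth, and neatly embedded.

**Theorem 1.2.** *If two connected surfaces in $X$ are topologically isotopic rel-boundary, then they are stably isotopic rel-boundary.*

Stabilization is necessary, even for disks in $B^4$ [Hay20], and no fixed number of handles is enough [Gut22].

Theorem 1.2 follows from a complete answer to Question 1.1. The *peripheral system* of a connected surface $\Sigma$ is the triple $\mathbb P=(G,P,\mu)$. Here $G=\pi_1(X\setminus\Sigma)$, the subgroup $P$ is the image of the fundamental group of the normal circle bundle, and $\mu\in P$ is the oriented meridian. In Section 3 we build a space $\mathcal X(\mathbb P)$ from this triple, and we associate to $\Sigma$ a *characteristic map* $X\to\mathcal X(\mathbb P)$. For a slice disk in $B^4$, the space is $K(G,1)\cup_\mu D^2$.

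**Theorem 1.3.** *Two connected surfaces in $X$ with the same boundary are stably isotopic rel-boundary if and only if, for some triple $\mathbb P$, they have characteristic maps $X\to\mathcal X(\mathbb P)$ that are homotopic rel-boundary.*

In the 4–sphere, every value of the invariant occurs.

**Theorem 1.4.** *Let $\mathbb P$ be the peripheral system of a connected surface in $S^4$. The stable isotopy classes of connected surfaces in $S^4$ with peripheral system isomorphic to $\mathbb P$ are in bijection with*
$$\pi_4(\mathcal X(\mathbb P))/\operatorname{Aut}(\mathbb P).$$
*The zero class consists of the surfaces that are stably isotopic to a ribbon surface.*

We now return to a knot $K\subset S^3$, with group $\pi$. A connected surface $\Sigma\subset B^4$ bounded by $K$ is *ribbon* if it is isotopic rel-boundary to one on which the radial function is Morse with no local maxima. It is *homotopy-ribbon* if $\pi\to\pi_1(B^4\setminus\Sigma)$ is onto. We call the kernel of this map the *kernel of $\Sigma$*. A disk is *handle-ribbon* if its exterior has a handle decomposition with no handles of index above two. Ribbon disks are handle-ribbon, and handle-ribbon disks are homotopy-ribbon.

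**Theorem 1.5.** *Let $K\subset S^3$ be any knot.*

1. *A connected surface bounded by $K$ is homotopy-ribbon if and only if it is stably isotopic rel-boundary to a ribbon surface.*
2. *Let $N\le[\pi,\pi]$ be a normal subgroup of $\pi$ containing the longitude. Suppose $G=\pi/N$ is finitely presented and $H_2(G)=H_3(G)=H_4(G)=0$. Then $K$ bounds a homotopy-ribbon surface with kernel $N$ and cyclic peripheral subgroup, and this surface is unique up to stable isotopy rel-boundary.*

*In particular, homotopy-ribbon disks with aspherical exteriors are classified up to stable isotopy rel-boundary by their kernels.*

The kernel also underlies the topological classification results of Conway and Powell for the groups $\mathbb Z$ and $BS(1,2)$ [CP21]. Theorem 1.5 holds in the smooth category and does not require the group to be good in the sense of Freedman.

For generalized square knots, we use the following earlier work.

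**Theorem 1.6** ([MZ22, Theorems 1.6 and 1.7], [MZ25]). *Fix $Q=Q_{p,q}$. The handlebodies over which the closed monodromy of $Q$ extends form a family of distinct handlebodies $H_{c/d}$, indexed by $c/d\in\mathbb Q$ with $c$ even. Each is the fiber of a fibered, handle-ribbon disk $D_{c/d}\subset B^4$ bounded by $Q$. Every fibered, homotopy-ribbon disk for $Q$ is isotopic rel-boundary to one of these. As unoriented disks, $D_{c/d}$ and $D_{c'/d'}$ are isotopic if and only if $c'/d'=\pm(c+2nd)/d$ for some $n\in\mathbb Z$.*

Both problems from the first paragraph have a positive answer after stabilization.

**Theorem 1.7.** *Fix $Q=Q_{p,q}$.*

1. *Every disk $D_{c/d}$ is stably isotopic rel-boundary to a ribbon surface.*
2. *Every handle-ribbon disk in $B^4$ bounded by $Q$, and so every ribbon disk, is stably isotopic rel-boundary to exactly one $D_{c/d}$.*
3. *As unoriented disks, $D_{c/d}$ and $D_{c'/d'}$ are stably isotopic if and only if they are isotopic.*

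Theorem 5.3 treats all fibered knots. We do not decide whether every $D_{c/d}$ is itself ribbon, or whether every ribbon disk for $Q$ is itself fibered. What remains of each question is whether the unknotted handles can be cancelled.

Our strategy follows Baykur and Sunukjian, who use Perron's embedded Morse theory [Per75] on a cobordism in $X\times I$. We also use Boyle's classification of handles [Boy88]. The additional step is to carry a covering space along the cobordism, which forces every handle to be unknotted. Classifying spaces for labeled links appear in the work of Fenn, Rourke, and Sanderson [FRS07], and the form of Theorem 1.3 is modeled on Kreck's stable classification [Kre99].

## 2. Tubes, colorings, and some background

Let $A$ be an oriented, neat, codimension-two submanifold of an oriented manifold $W$. We write $E_A$ for its exterior and $S_A\subset\partial E_A$ for its normal circle bundle.

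### 2.1. Tubing along cords

A *cord* for a surface $\Sigma\subset X$ is an embedded arc in the interior of $X$ that meets $\Sigma$ only at its endpoints, where it is normal to $\Sigma$. We also regard a cord as a path in $E_\Sigma$ with endpoints on $S_\Sigma$.

Thicken a cord to a copy of $I\times D^2$ meeting $\Sigma$ in $\partial I\times D^2$, and replace these two disks with $I\times\partial D^2$. We always choose the thickening so that the new surface inherits an orientation, and we call this operation *tubing*. A thickening is a field of oriented planes in the rank-three normal bundle of the cord, prescribed at the ends. Since $S^2$ is simply connected, the cord determines the new surface up to isotopy.

**Lemma 2.1** (cf. [Boy88]). *Let $\Sigma$ be connected, with peripheral system $(G,P,\mu)$.*

1. *Suppose each of $k$ disjoint cords is homotopic rel endpoints into $S_\Sigma$. Then tubing along them gives a surface isotopic rel-boundary to $\Sigma\#^kT$.*
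2. *Tubing along a cord that represents $w\in G$ replaces $G$ with $G/\langle\!\langle[w,\mu]\rangle\!\rangle$. The new peripheral subgroup is generated by the images of $P$ and $w$.*

*Proof.* In (1), let the endpoints move in the connected space $S_\Sigma$. The cords are then homotopic to $k$ short, standard cords. By general position, a homotopy of arcs in a 4–manifold can be replaced by an isotopy, during which the endpoints stay distinct in $\Sigma$. Tubing along a short, standard cord is connected sum with $T$.

For (2), a 4–ball neighborhood of the cord meets the old surface in two trivial disks and the new surface in an unknotted annulus. The local group changes from the free group on two meridians to its quotient identifying them. Van Kampen's theorem gives the first claim. A loop running along the tube represents $w$ up to a power of $\mu$, which gives the second. ∎

### 2.2. Colorings

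Fix a triple $\mathbb P=(G,P,\mu)$, where $G$ is a countable group, $P\le G$, and $\mu$ is central in $P$. A *coloring* of $A\subset W$ consists of

- a principal $G$–bundle $\widetilde E\to E_A$, and
- a principal $P$–subbundle $\widetilde S\subset\widetilde E|_{S_A}$ with holonomy $\mu$ around every oriented fiber of $S_A$.

A basepoint in $\widetilde S$ determines a holonomy homomorphism $\rho\colon\pi_1(E_A)\to G$.

A coloring of a connected surface is *faithful* if $\widetilde E$ is connected and simply connected and $\widetilde S$ is connected. Equivalently, $\rho$ is an isomorphism from the peripheral system of the surface to $\mathbb P$. Every connected surface has a faithful coloring by its own peripheral system: take the universal cover of $E_\Sigma$ and one component of the preimage of $S_\Sigma$.

A cord for a colored surface is *compatible* if its lifts that begin in $\widetilde S$ also end in $\widetilde S$. For a cord representing $w\in\pi_1(E_\Sigma)$, this means $\rho(w)\in P$.

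**Lemma 2.2.** *If $\Sigma$ is faithfully colored, then tubing along $k$ disjoint compatible cords gives a surface isotopic rel-boundary to $\Sigma\#^kT$.*

*Proof.* Each cord lifts to a path with both ends in $\widetilde S$. Since $\widetilde S$ is connected and $\widetilde E$ is simply connected, the lift is homotopic rel endpoints into $\widetilde S$. Project the homotopy and apply Lemma 2.1(1). ∎

We need a way to modify colorings locally. Suppose $W$ is a ball. Linking number with $A$, followed by $1\mapsto\mu$, defines a principal $\langle\mu\rangle$–bundle over $E_A$. Enlarge its structure group to $G$ over $E_A$ and to $P$ over $S_A$. We call any coloring isomorphic to the result *abelian*.

**Lemma 2.3.** *Let $W$ be a ball and let $A\subset W$ be colored.*

1. *If $A$ is connected and $\pi_1(E_A)\cong\mathbb Z$, then the coloring is abelian.*
2. *If $W$ is a neighborhood of a cord and $A$ is the pair of disks at its ends, then the coloring is abelian if and only if the cord is compatible.*

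*Proof.* A coloring is determined by $\rho$ together with the position of $\widetilde S$ over each component of $A$. In (1), $\rho$ sends the generator to $\mu$, and the only component carries the basepoint.

In (2), compatibility says that $\widetilde S$ over the second disk is obtained from $\widetilde S$ over the first by transport along the cord. It follows that both meridians, joined by the cord, have holonomy $\mu$. These meridians generate the group, so the coloring is abelian. Conversely, in an abelian coloring the cord lifts within the $\langle\mu\rangle$–bundle, so it is compatible. ∎

A *colored cobordism* between colored surfaces is a colored 3–manifold in $X\times I$ that restricts to them at the ends and is a product over $\partial X$.

Suppose a coloring is abelian on a ball $B\subset X$. If we alter the surface by a cobordism supported in $B$, then we can give that cobordism the abelian coloring over $B\times I$ and the product coloring elsewhere. The two agree over $\partial B\times I$, since linking numbers there depend only on the link in $\partial B$.

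By Lemma 2.3, each of the following therefore defines a colored cobordism and changes the coloring only in a ball:

- tubing along a compatible cord, or undoing a tube;
- creating or deleting a split, unknotted 2–sphere.

Conversely, let a colored cobordism have Morse height function. A small ball around a critical point meets it in a trivial disk, so the coloring is abelian there. Hence the level colorings change by exactly these moves. In particular, the cord at an index-one critical point is compatible.

## 3. The space $\mathcal X(\mathbb P)$

In this section we translate colored cobordism into homotopy theory. Define a Lie group
$$\mathbb G=(P\times\mathbb R)/\langle(\mu,-1)\rangle .$$
It contains $P$ as a discrete normal subgroup, with quotient $S^1$. Thus
$$\mathcal S=E\mathbb G/P$$
is both a $K(P,1)$ and a principal circle bundle over $B\mathbb G$. Let $\mathcal D\to B\mathbb G$ be the associated disk bundle. Using a mapping cylinder, choose a model of $BG$ that contains $\mathcal S$, with the inclusion inducing $P\hookrightarrow G$. Set
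$$\mathcal X=\mathcal X(\mathbb P)=BG\cup_{\mathcal S}\mathcal D .$$
By van Kampen's theorem, $\pi_1(\mathcal X)=G/\langle\!\langle\mu\rangle\!\rangle$.

A *classifying map* for $A\subset W$ is a continuous map $W\to\mathcal X$ that sends $E_A$ into $BG$ and sends a closed tubular neighborhood of $A$ to $\mathcal D$ by an oriented bundle map. It induces a coloring of $A$, by pulling back $EG\to BG$ and its subbundle $E\mathbb G\to\mathcal S$. A *characteristic map* for a connected surface is a classifying map that induces a faithful coloring.

**Proposition 3.1.**

1. *Every coloring of $A\subset W$ is induced by a classifying map. This map can be chosen to extend a given classifying map for the restricted coloring on $\partial W$.*
2. *A map $W\to\mathcal X$ that restricts to a classifying map on $\partial W$ is homotopic rel-boundary to a classifying map for some $A\subset W$.*

*Proof.* The circle action on $S_A$ lifts to a flow on $\widetilde S$ that commutes with $P$. Its time-one map is the action of $\mu$. This makes $\widetilde S\to A$ a principal $\mathbb G$–bundle. Classify that bundle, extending the given map on $\partial A$. The result is a bundle map from the tubular neighborhood to $\mathcal D$, whose restriction $S_A\to\mathcal S$ classifies $\widetilde S$. The $G$–bundle $\widetilde E$ is now classified over all of $\partial E_A$, and the universal property of $BG$ extends the map over $E_A$. This proves (1).

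Part (2) is Thom's transversality argument, applied to the zero section of $\mathcal D$. Its preimage $A$ has an oriented normal bundle, and so is oriented. A radial homotopy then gives a classifying map. ∎

Applying the proposition to $X$ and to $X\times I$ shows that colored cobordism corresponds to homotopy of classifying maps. In particular, the colored cobordism classes of surfaces in $S^4$ form the set $[S^4,\mathcal X]$. The group $\operatorname{Aut}(\mathbb P)$ acts on colorings, and hence on this set.

**Lemma 3.2.** *Suppose $\mu$ normally generates $G$, $H_1(G)\cong\mathbb Z$, and $P=\langle\mu\rangle$. If $H_2(G)=H_3(G)=H_4(G)=0$, then $\mathcal X$ is 4–connected.*

*Proof.* Here $\mathbb G\cong\mathbb R$, so $\mathcal X\simeq BG\cup_\mu D^2$. This space is simply connected. Since $\mu$ generates $H_1(G)\cong\mathbb Z$, we have $H_k(\mathcal X)\cong H_k(G)$ for $k\ge2$. The Hurewicz theorem finishes the proof. ∎

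## 4. The proof of Theorem 1.3

### 4.1. From cobordisms to unknotted handles

The main step is the following.

**Proposition 4.1.** *If two faithfully colored surfaces $\Sigma_0,\Sigma_1\subset X$ are joined by a colored cobordism, then they are stably isotopic rel-boundary.*

*Proof.* Let $M\subset X\times I$ be the cobordism. Isotope it rel-boundary, carrying the coloring along, so that the height function is Morse and the critical points of index $k$ lie at height $(k+1)/5$. This is the rearrangement theorem for embedded cobordisms of codimension two [Per75, BP16]. It rests on general position: the core of an index-$j$ point and the cocore of an index-$k$ point have dimensions $j$ and $3-k$ in a 4–dimensional level, so they are disjoint when $j\le k$.

Let $\Sigma$ be the colored level at height $1/2$. Between critical heights, the levels change by ambient isotopy. Read $M$ upward from $\Sigma_0$ and downward from $\Sigma_1$, and replace these two surfaces by isotopic ones. By Section 2.2, we obtain the following for $i=0,1$.

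(a) There is a union $U_i$ of 2–spheres bounding disjoint 3–balls in $X\setminus\Sigma_i$. The surface $\Sigma_i\sqcup U_i$ has a coloring that agrees with the faithful coloring of $\Sigma_i$ outside small neighborhoods of these balls.

(b) Tubing $\Sigma_i\sqcup U_i$ along a system $\mathbf c_i$ of disjoint compatible cords gives $\Sigma$, up to isotopy of colored surfaces.

We first absorb the spheres. For each sphere of $U_i$, start a path at a point of $\widetilde S$ over that sphere, and let it run outward, away from the 3–ball. The cover $\widetilde E$ for $\Sigma_i$ is connected, and it remains connected when the neighborhoods of the 3–balls are removed. So the path can be continued, avoiding these neighborhoods, to a point of $\widetilde S$ over $\Sigma_i$. Project these paths to $X$ and put them in general position. We obtain disjoint compatible cords $\mathbf e_i$, one joining each sphere to $\Sigma_i$. Their interiors miss the 3–balls and the cords $\mathbf c_i$.

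Let $\Sigma_i^*$ be the colored surface obtained by tubing $\Sigma_i\sqcup U_i$ along $\mathbf e_i$. Each 3–ball, together with its thickened cord, is a 3–ball that meets $\Sigma_i$ in a disk on its boundary. Thus $\Sigma_i^*$ differs from $\Sigma_i$ by an isotopy supported in disjoint 4–balls, each of which meets both surfaces in a trivial disk. The colorings agree outside these 4–balls, and a coloring of a trivial disk is determined by its restriction to the boundary. It follows that $\Sigma_i^*$ is faithfully colored.

Next we build a common stabilization. Take the tubes along $\mathbf c_i$ thin enough to miss $\mathbf e_i$. By (b), we may then regard both $\mathbf e_0$ and $\mathbf e_1$ as systems of compatible cords for $\Sigma$. Make them disjoint, and let $\Sigma^*$ be the result of tubing $\Sigma$ along $\mathbf e_0\cup\mathbf e_1$.

We claim that $\Sigma^*$ is a stabilization of $\Sigma_0$. View $\Sigma$ as $\Sigma_0\sqcup U_0$ tubed along $\mathbf c_0$. By general position, $\mathbf e_1$ misses the cocore disks of these tubes, including their boundary circles. The 4–balls in which the tubing takes place are regular neighborhoods of these disks. We can therefore isotope $\mathbf e_1$ out of them, as cords for $\Sigma$, without moving $\mathbf e_0$. This preserves compatibility and the isotopy class of $\Sigma^*$.

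Now $\mathbf c_0$, $\mathbf e_0$, and $\mathbf e_1$ are disjoint compatible cords for $\Sigma_0\sqcup U_0$, and tubing along all of them gives $\Sigma^*$. Tube along $\mathbf e_0$ first. This changes the coloring only near $\mathbf e_0$, so $\mathbf c_0\cup\mathbf e_1$ is a system of compatible cords for the faithfully colored surface $\Sigma_0^*$. By Lemma 2.2, $\Sigma^*$ is isotopic rel-boundary to $\Sigma_0\#^{k_0}T$ for some $k_0$.

The same argument with the indices exchanged shows that $\Sigma^*$ is isotopic rel-boundary to $\Sigma_1\#^{k_1}T$ for some $k_1$. ∎

*Proof of Theorem 1.3.* Suppose $X\times I\to\mathcal X$ is a homotopy rel-boundary between characteristic maps. Proposition 3.1(2) turns it into a colored cobordism, and Proposition 4.1 gives the stable isotopy.

Conversely, give $\Sigma_0$ its faithful coloring. A short, standard cord is compatible. By Lemma 2.1(2) with $w=1$, tubing along it, or undoing such a tube, preserves faithfulness. So a stable isotopy traces out a colored cobordism from $\Sigma_0$ to a faithful coloring of $\Sigma_1$. Classify this cobordism by a map that is independent of the $I$ coordinate on $\partial X\times I$. This map is the required homotopy. ∎

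*Proof of Theorem 1.2.* We need only a homeomorphism $h$ of $X$ that is homotopic to the identity rel-boundary and takes $\Sigma_0$ to $\Sigma_1$, preserving orientations. We may assume that $h$ is the identity on a collar of $\partial X$.

Normal bundles of locally flat surfaces in 4–manifolds are unique up to ambient isotopy [FQ90, Section 9.3]. So we may also assume that $h$ carries a tubular neighborhood of $\Sigma_0$ to one of $\Sigma_1$ by a bundle map. If $c$ is a characteristic map for $\Sigma_1$, then $c\circ h$ is one for $\Sigma_0$. These two maps are homotopic rel-boundary, and Theorem 1.3 applies. ∎

### 4.2. Realizing the invariant

Call $\mathbb P$ *admissible* if the following hold:

- $G$ is finitely presented and $P$ is finitely generated;
- $\mu$ normally generates $G$, and $H_1(G)\cong\mathbb Z$;
- $H_2(G)$ is generated by the tori of the commuting pairs $(x,\mu)$ with $x\in P$.

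The peripheral system of a connected surface $\Sigma\subset S^4$ is admissible. Indeed, $H_2(E_\Sigma)$ is generated by the tori in $S_\Sigma$ lying over curves in $\Sigma$, and it surjects onto $H_2(G)$.

The group theory in the next proof follows Simon's treatment of Wirtinger presentations [Sim80].

**Proposition 4.2.** *Let $\mathbb P$ be admissible. Consider a colored surface, possibly empty, in $S^4$, or a colored surface in $B^4$ bounded by a knot. It can be made connected and faithfully colored by creating split, unknotted spheres and then tubing along compatible cords.*

*Proof.* Finitely many conjugates of $\mu$ generate $G$. Create one sphere for each of them, choosing its local coloring so that its meridian has that holonomy. Now $\widetilde E$ is connected, so any two components of the surface are joined by a compatible cord. After tubing, we may assume that the surface $\Sigma$ is connected and that
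$$\rho\colon\Pi=\pi_1(E_\Sigma)\to G$$
is onto. Tube along cords whose holonomies generate $P$. By Lemma 2.1(2), we may then assume that the peripheral subgroup of $\Sigma$ maps onto $P$.

Let $m\in\Pi$ be the meridian and let $R=\ker\rho$. The map $\rho$ is an isomorphism on $H_1$. It is onto on $H_2$, because each torus $(x,\mu)$ lifts to a peripheral torus. The five-term exact sequence
$$H_2(\Pi)\to H_2(G)\to R/[\Pi,R]\to H_1(\Pi)\to H_1(G)$$
gives $R=[\Pi,R]$.

Since $m$ normally generates $\Pi$, killing the commutators $[r,m]$ for $r\in R$ makes the image of $R$ central. These commutators therefore normally generate $R$. Finitely many of them suffice, because $\Pi$ is finitely generated and $G$ is finitely presented. A cord representing $r\in R$ is compatible. By Lemma 2.1(2), tubing along finitely many such cords makes $\rho$ an isomorphism. ∎

*Proof of Theorem 1.4.* The space $\mathcal X$ is simply connected, so $[S^4,\mathcal X]=\pi_4(\mathcal X)$. Any two faithful colorings of a surface differ by an automorphism of $\mathbb P$. By Theorem 1.3, characteristic maps give a well-defined injection from stable isotopy classes to $\pi_4(\mathcal X)/\operatorname{Aut}(\mathbb P)$. Propositions 3.1 and 4.2 show that it is onto.

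Recall that a ribbon surface in $S^4$ is one obtained by tubing an unlink of 2–spheres. Undoing the tubes and deleting the spheres gives a colored cobordism to the empty surface, so a ribbon surface has class zero. On the other hand, Proposition 4.2 applied to the empty surface produces a faithfully colored ribbon surface. By injectivity, every surface of class zero is stably isotopic to it. ∎

**Remark 4.3.** The homotopy class cannot be dropped. The 2–twist spun trefoil has a nontrivial quandle cocycle invariant [CJKLS03]. That invariant is unchanged by unknotted handles and is trivial for ribbon surfaces. So this 2–knot is not stably ribbon, although some ribbon surface has the same peripheral system.

## 5. Finding ribbon surfaces among stabilized disks

### 5.1. The proof of Theorem 1.5

**Proposition 5.1.** *Let $\Sigma\subset B^4$ be a homotopy-ribbon surface bounded by a knot $K$, with $m$ local maxima. Then $\Sigma\#^mT$ is ribbon.*

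*Proof.* Move the maxima above all other critical points. We may then choose a collar $S^3\times[0,1]$, with $S^3\times\{1\}=\partial B^4$, that meets $\Sigma$ in
$$(K\times[0,1])\ \cup\ (\partial\Delta\times[0,\tfrac12])\ \cup\ (\Delta\times\{\tfrac12\}).$$
Here $\Delta=\Delta_1\cup\dots\cup\Delta_m$ is a union of disjoint disks in $S^3\setminus K$, and there are no maxima outside the collar.

For each $j$, choose an arc $a_j\subset S^3$ from $\partial\Delta_j$ to $K$ whose interior misses $K\cup\Delta$. Placed at height $1/4$, it is a cord for $\S$.

The inclusion $S^3\setminus(K\cup\Delta)\subset S^3\setminus K$ is an isomorphism on fundamental groups. Loops in the smaller space can be pushed up to $\partial B^4$ without meeting $\Sigma$. Since $\Sigma$ is homotopy-ribbon, these loops represent every element of $\pi_1(E_\Sigma)$. We can therefore reroute each $a_j$ along such a loop so that it becomes homotopic into $S_\Sigma$. By general position, the arcs can be taken embedded and disjoint. By Lemma 2.1(1), tubing along them gives $\Sigma\#^mT$.

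Thicken the arcs to bands $b=b_1\cup\dots\cup b_m$ in $S^3$ that are compatible with the orientations. Let $K'$ be the knot obtained from $K\cup\partial\Delta$ by surgery along $b$. In the collar, the tubed surface is isotopic to
$$\big((K\cup\partial\Delta)\times[0,\tfrac14]\big)\cup\big(b\times\{\tfrac14\}\big)\cup\big(K'\times[\tfrac14,\tfrac12]\big)\cup\big((b\cup\Delta)\times\{\tfrac12\}\big)\cup\big(K\times[\tfrac12,1]\big).$$
Each $b_j\cup\Delta_j$ is an embedded disk that meets $K$ in a single arc of its boundary. These disks guide an isotopy from $K'$ to $K$. The part of the surface above height $1/4$ can be tilted to the trace of this isotopy, which has no critical points. Thus each maximum has been replaced by a saddle. ∎

*Proof of Theorem 1.5.* Ribbon surfaces are homotopy-ribbon, and stabilization does not change the map $\pi\to\pi_1(B^4\setminus\Sigma)$. Part (1) therefore follows from Proposition 5.1.

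For (2), let $\mathbb P=(G,\langle\mu\rangle,\mu)$, where $\mu$ is the image of the meridian of $K$. This triple is admissible, and $\mathcal X$ is 4–connected by Lemma 3.2. Since $N$ contains the longitude, the quotient map $\pi\to G$ defines a coloring of $K\subset S^3$. Fix a classifying map $c_K\colon S^3\to\mathcal X$ for it.

Because $\pi_3(\mathcal X)=0$, the map $c_K$ extends over $B^4$. Propositions 3.1 and 4.2 then give a faithfully colored surface $\Sigma$ whose boundary is the colored knot $K$. The composition
$$\pi\to\pi_1(E_\Sigma)\xrightarrow{\ \cong\ }G$$
is the quotient map. So $\Sigma$ is homotopy-ribbon, with kernel $N$ and peripheral subgroup $\langle\mu\rangle$.

Any surface with these properties has a faithful coloring that extends the coloring of $K$, and hence a characteristic map that extends $c_K$. Because $\pi_4(\mathcal X)=0$, any two extensions of $c_K$ are homotopic rel-boundary. Uniqueness follows from Theorem 1.3.

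Finally, the exterior of a slice disk is a homology circle with cyclic peripheral subgroup, and the longitude lies in the kernel. If the exterior is aspherical, then its group has no homology above degree one, so (2) applies. ∎

### 5.2. Fibered knots

Let $K$ be a fibered knot with fiber $F$ of genus $g$. Let $\widehat F=F\cup D^2$, and let $\widehat\varphi$ be the closed monodromy. Suppose $\widehat\varphi$ extends over a handlebody $H$ with $\partial H=\widehat F$. Then
$$N_H=\ker(\pi_1(F)\to\pi_1(H))$$
is a normal subgroup of $\pi$. By Dehn's lemma, it determines $H$.

The quotient $\pi/N_H$ is the group of the mapping torus of the extension, which is aspherical. The monodromy minus the identity is onto on $H_1(F)$. It is therefore onto, and so invertible, on $H_1(H)$. Thus the mapping torus is a homology circle, and $N_H$ satisfies the hypotheses of Theorem 1.5(2).

The next lemma combines the theorem of Casson and Gordon [CG83] with one of Kochloukova, as observed in [AR26, Section 2]. We include an argument for completeness.

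**Lemma 5.2.** *The kernel of any handle-ribbon disk bounded by $K$ is $N_H$, for a unique handlebody $H$ over which $\widehat\varphi$ extends.*

*Proof.* Let $Z$ be the exterior of the disk and let $G=\pi_1(Z)$. Since $\chi(Z)=0$, the handle decomposition gives a presentation of $G$ with one more generator than relators. The commutator subgroup $G'$ is the image of $\pi_1(\widehat F)$, so it is finitely generated. Kochloukova proved that if a group has deficiency one, abelianization $\mathbb Z$, and finitely generated commutator subgroup, then that subgroup is free [Koc06]. So $G'$ is free.

By Milnor duality [Mil68], the infinite cyclic cover of $Z$ satisfies rational Poincaré duality like a 3–manifold with boundary $\widehat F$. Hence the image of $H_1(\widehat F;\mathbb Q)$ in $H_1(G';\mathbb Q)$ has dimension $g$. This map is onto, so $G'$ has rank $g$.

Every surjection from $\pi_1(\widehat F)$ to a free group of rank $g$ is induced by a handlebody $H$ bounded by $\widehat F$ [Jac69]. The kernel here is invariant under $\widehat\varphi$, so $\widehat\varphi$ extends over $H$ by Dehn's lemma. ∎

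**Theorem 5.3.** *Let $K$ be a fibered knot. Two handle-ribbon disks in $B^4$ bounded by $K$ are stably isotopic rel-boundary if and only if they determine the same handlebody. Moreover, for every handlebody $H$ over which $\widehat\varphi$ extends, $K$ bounds a ribbon surface in the standard 4–ball with kernel $N_H$ and cyclic peripheral subgroup.*

*Proof.* The first statement follows from Lemma 5.2 and Theorem 1.5(2), since the kernel is unchanged by stable isotopy rel-boundary. For the second, take the surface given by Theorem 1.5(2) and stabilize it using Proposition 5.1. ∎

The Casson–Gordon construction realizes $N_H$ by a fibered disk in a homotopy 4–ball. Whenever that ball is standard, Theorem 5.3 shows that every ribbon disk with kernel $N_H$ is stably isotopic to the fibered one. This is the situation for generalized square knots.

*Proof of Theorem 1.7.* Part (1) follows from Proposition 5.1, since each $D_{c/d}$ is homotopy-ribbon. By Theorem 1.6, the disks $D_{c/d}$ realize each handlebody exactly once, so (2) follows from Theorem 5.3.

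For (3), a stable isotopy from $D_{c/d}$ to $D_{c'/d'}$ ends in a diffeomorphism $\Psi$ of $B^4$ that preserves $Q$ and is isotopic to the identity. The disk $\Psi(D_{c/d})$ is fibered and homotopy-ribbon, and it has the same kernel as $D_{c'/d'}$. By Theorem 1.6, it is isotopic rel-boundary to a disk in the family, and the kernel forces that disk to be $D_{c'/d'}$. So $D_{c/d}$ is isotopic to $D_{c'/d'}$. The converse is immediate. ∎
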